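\documentclass{amsart}

\usepackage{amsthm,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\from}{\colon\thinspace}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\putinbox}[1]{\medskip\noindent\fbox{\parbox{0.97\textwidth}{#1}}\medskip}

\begin{document}

\title[Sharp stability for A/QI triples]{Sharp stability for A/QI triples and the divergence of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

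\begin{abstract}
Abbott and Manning proved that the subgroup $H$ in an A/QI triple $(G,X,H)$ is stable when $G$ is finitely generated. We prove a quantitative version of this theorem and show that it is optimal. Stability only asks that the divergence of $H$ be superlinear. We show that it is at least a multiple of $r\log\log r$ at almost all scales, and we determine exactly how often it can be smaller. The same bounds govern the Morse and contraction properties of $H$, and the divergence of every finitely generated acylindrically hyperbolic group. An explicit acylindrically hyperbolic group with five generators and six relators has divergence $r\log\log r$. Our examples answer questions of Ol'shanskii--Osin--Sapir and of Abbott--Hume.
\end{abstract}
\maketitle

\section{Introduction}

A quasi-convex subgroup of a hyperbolic group has two related features. Quasi-geodesics with endpoints in the subgroup stay close to it, and a path which travels alongside the subgroup at distance $r$ is exponentially long in $r$. The stable subgroups of Durham--Taylor \cite{DT} retain the first feature in an arbitrary finitely generated group. Of the second, only a qualitative statement survives: the Morse property is equivalent to superlinear divergence, and also to sublinear contraction of nearest-point projections \cite{ACGH17,Tran}.

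Many stable subgroups come from actions on hyperbolic spaces. Sisto showed that hyperbolically embedded subgroups, and hence loxodromic WPD elements, have the Morse property \cite{Sisto16}. Abbott--Manning carried his method over to the following setting.

\begin{definition}[\cite{AM}]
Let $G$ act by isometries on a geodesic Gromov hyperbolic space $X$, let $H<G$ be infinite and finitely generated, and let $x_0\in X$. We call $(G,X,H)$ an \emph{A/QI triple} if $h\mapsto hx_0$ is a quasi-isometric embedding of $H$ and the action is \emph{acylindrical along} $Hx_0$. The latter means that for each $\varepsilon\ge0$ there are $R,M$ so that, for all $z,z'\in Hx_0$ with $d_X(z,z')\ge R$, at most $M$ elements of $G$ move both $z$ and $z'$ by at most $\varepsilon$.
\end{definition}

They proved that if $(G,X,H)$ is an A/QI triple and $G$ is finitely generated, then $H$ is stable in $G$ \cite[Theorem~1.5]{AM}. More recently, Ding--Yang showed that the projection to a WPD axis in $X$ tracks the projection in the word metric sublinearly \cite{DY}. None of these results gives a rate. The quadratic divergence familiar from mapping class groups cannot be expected in general. Abbott--Hume found a generalized loxodromic element which contracts no better than $r/\log r$ \cite[Theorem~1.2]{AH}, and Brady--Tran found Morse elements of divergence $r\log r$ in finitely presented groups \cite{BT}.

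In this paper we find the best possible rate. It is expressed by a limit on how often a function may be small. We write $\bN=\{1,2,\dots\}$, and we call the sets $I_j=\bN\cap[2^j,2^{j+1})$, $j\ge0$, \emph{dyadic intervals}.

\begin{definition}\label{def:admissible}
A function $F\from\bN\to[0,\infty]$ is \emph{admissible} if there is a constant $C>0$ so that, for every $L\ge1$, the set $\{r\mid F(r)\le L\}$ meets at most $e^{CL}$ dyadic intervals.
\end{definition}

An admissible function tends to infinity, and it exceeds a fixed multiple of $\log\log r$ on all but $\sqrt N$ of the first $N$ dyadic intervals, for large $N$. A non-decreasing function is admissible exactly when it grows at least as fast as a multiple of $\log\log r$ (Lemma~\ref{lem:admissible}).

Fix a finite generating set of $G$, with word metric $d$. By a \emph{path} we mean an edge path in the Cayley graph. The \emph{depth} of $a\in G$ is $d(a,H)$, and the depth of a path is the largest depth of one of its vertices. An \emph{$r$--detour} is a path whose vertices all have depth at least $r$, and whose endpoints have depth exactly $r$ and are at least $3r$ apart. Our main result strengthens the theorem of Abbott--Manning.

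\begin{theorem}\label{thm:main}
Let $(G,X,H)$ be an A/QI triple with $G$ finitely generated. There is an admissible function $F\from\bN\to(0,\infty)$ so that the following hold for every $r\in\bN$.
\begin{enumerate}
\item If a $\tau$--quasi-geodesic with endpoints in $H$ has depth $r$, then $\tau\ge F(r)$.
\item Every $r$--detour has length at least $rF(r)$.
\item If $d(a,b)\le d(a,H)=r$, and $h,h'$ are points of $H$ nearest to $a,b$ respectively, then $d(h,h')\le r/F(r)$.
\end{enumerate}
\end{theorem}

Stability says that the depths of the $\tau$--quasi-geodesics with endpoints in $H$ lie in finitely many dyadic intervals. Statement (1) says that they lie in at most $e^{C\tau}$ of them. The conclusion of Theorem~\ref{thm:main} is strictly stronger than stability (Example~\ref{ex:stable}). The proof does not rely on the earlier theorem, and it applies equally to hyperbolically embedded subgroups (Remark~\ref{rem:he}). It also bounds the divergence function $\Div_G$ of the ambient group, whose definition is recalled in Section~\ref{sec:prelim}.

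\begin{theorem}\label{thm:div}
If $G$ is finitely generated and acylindrically hyperbolic, then $\Div_G(r)/r$ is admissible. In particular $\Div_G(r)$ is not $o(r\log\log r)$.
\end{theorem}

In neither theorem can admissibility be replaced by a stronger lower bound.

\begin{theorem}\label{thm:sharp}
Let $F\from\bN\to\bN$ be admissible. There are an A/QI triple $(G,T,H)$ and a constant $C$, with $G$ finitely generated and acylindrically hyperbolic, $T$ a tree and $H\cong\bZ$, so that the following hold for every $r\in\bN$.
\begin{enumerate}
\item Some $CF(r)$--quasi-geodesic with endpoints in $H$ has depth in $[r,4r]$.
\item Some $r$--detour has length at most $CrF(r)$.
\item There are $a,b\in G$ with $d(a,b)\le d(a,H)\le r$ whose nearest points in $H$ are at least $r/(CF(r))-1$ apart.
\item $\Div_G(r)\le CrF(r)$.
\end{enumerate}
If $F$ is computable, then $G$ can be taken to be finitely presented.
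\end{theorem}

Thus, for an arbitrary $F\from\bN\to\bN$, some finitely generated acylindrically hyperbolic group has divergence $O(rF(r))$ \emph{if and only if} $F$ is admissible. The critical rate is attained by a small presentation. We write $f\asymp g$ if $f/g$ is bounded away from $0$ and $\infty$ for large arguments.

\begin{theorem}\label{thm:explicit}
The group
\[
G_0=\left\langle y,u,v,t,\theta\ \middle|\
\begin{array}{l}
uyu^{-1}=y^2,\quad vuv^{-1}=u^2,\quad \theta t\theta^{-1}=ty,\\
{[t,y]}=[t,u]=[t,v]=1
\end{array}\right\rangle
\]
is acylindrically hyperbolic, and $\Div_{G_0}(r)\asymp r\log\log r$.
\end{theorem}

Ol'shanskii--Osin--Sapir asked whether a finitely presented group can have divergence strictly between linear and quadratic \cite[Problem~7.10]{OOS}. Theorem~\ref{thm:explicit} gives a positive answer; we know of no earlier example. Brady--Tran realized $r^\alpha$ for a dense set of $\alpha\ge2$ \cite{BT}. In the range below $r^2$ we can say which regular functions occur.

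\begin{theorem}\label{thm:spectrum}
Let $f\from[1,\infty)\to[1,\infty)$ be non-decreasing, with $f(r)/r$ non-increasing. There is a finitely generated acylindrically hyperbolic group $G$ with $\Div_G(r)\asymp rf(r)$ if and only if $\liminf_{r\to\infty} f(r)/\log\log r>0$. In that case $G$ can be taken to be finitely presented, provided $\lceil f\rceil$ is computable on $\bN$.
\end{theorem}

In particular $r^\alpha$ occurs for every $\alpha\in(1,2]$, and it occurs for a finitely presented group when $\alpha$ is rational. We also show that no fixed rate of contraction is valid at \emph{all} scales, which answers a question of Abbott--Hume (Corollary~\ref{cor:AH}).

The lower bounds rest on Lemma~\ref{lem:count}, a counting version of Sisto's geometric separation argument \cite[Lemma~3.3]{Sisto16}. Acylindricity has been used as a counting device in a different context, that of genericity, by Choi \cite{Choi} and Ding--Yang \cite{DY2}. Our examples modify the group $G_2$ of Brady--Tran \cite{BT}, whose stable letter has subquadratic divergence although the group has quadratic divergence. The HNN relation, and the idea of pushing a path outward along powers of one generator, come from their paper. We make two changes. That generator is made central in the vertex group, so that every path can be pushed cheaply. We also ask for only one short power of a distorted element per dyadic interval, which allows rates below $r\log r$.

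\subsection*{Outline}
Section~\ref{sec:prelim} contains conventions and two elementary lemmas. Theorems~\ref{thm:main} and~\ref{thm:div} are proved in Section~\ref{sec:stability}. Section~\ref{sec:hnn}, which is independent of Section~\ref{sec:stability}, studies a family of HNN extensions. In Section~\ref{sec:examples} we choose members of this family to prove Theorems~\ref{thm:sharp}, \ref{thm:explicit} and~\ref{thm:spectrum}. Section~\ref{sec:questions} lists two questions.

\section{Preliminaries}\label{sec:prelim}

Generating sets are symmetric, and $|g|=d(1,g)$. A path $p$ has length $\ell(p)$ and endpoints $p_-,p_+$. Its vertices are counted with multiplicity. We call $p$ a \emph{$\tau$--quasi-geodesic}, where $\tau\ge1$, if every subpath $q$ satisfies $\ell(q)\le\tau\,d(q_-,q_+)+\tau$.

A subgroup $H$ is \emph{strongly quasi-convex} if for each $\tau$ the $\tau$--quasi-geodesics with endpoints in $H$ have bounded depth. Allowing discontinuous quasi-geodesics gives the same notion, by \cite[III.H.1.11]{BH}. A subgroup is stable if and only if it is hyperbolic and strongly quasi-convex \cite[Theorem~4.8]{Tran}.

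\begin{definition}[\cite{DMS}]
For $a,b,c\in G$ with $r_0=\min\{d(a,c),d(b,c)\}>0$, consider the paths from $a$ to $b$ whose vertices are all at distance at least $r_0/2-2$ from $c$. Let $\operatorname{div}(a,b,c)\in[0,\infty]$ be the infimum of their lengths. The \emph{divergence} $\Div_G(r)$ is the supremum of $\operatorname{div}(a,b,c)$ over all such triples with $d(a,b)\le r$.
\end{definition}

A loxodromic element $g$ is \emph{WPD} if the action is acylindrical along an orbit of $\langle g\rangle$. By Osin \cite[Theorems~1.2 and~1.4]{Osin}, such an element is \emph{generalized loxodromic}, that is, loxodromic for some acylindrical action on a hyperbolic space. A group is acylindrically hyperbolic if and only if it contains such an element and is not virtually cyclic.

\begin{lemma}\label{lem:admissible}
Let $F\from\bN\to[0,\infty]$.
\begin{enumerate}
\item If $F$ is admissible, then $F(r)\to\infty$. If moreover $F'\ge cF$ outside a finite set, for some $c>0$, then $F'$ is admissible.
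\item If $F$ is admissible, there is $c>0$ so that, for large $N$, at most $\sqrt N$ of $I_0,\dots,I_{N-1}$ contain an $r\ge3$ with $F(r)\le c\log\log r$.
\item If $F$ is non-decreasing, then $F$ is admissible if and only if
\[\liminf_{r\to\infty} F(r)/\log\log r>0.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows directly from the definition. For (2), note that $\log\log r\le\log N$ when $r<2^N$, and take $c=1/(2C)$ and $L=c\log N$. If $F$ is non-decreasing and admissible, then taking $L=\max\{1,F(r)\}$ gives $\log_2r\le e^{CL}$. Conversely, $\log\log(r+2)\le L$ holds on at most $e^{2L}$ dyadic intervals, so the other half of (3) follows from (1).
\end{proof}

\begin{lemma}\label{lem:excursion}
Let $G$ be an HNN extension of $V$ with stable letter $\theta$, generated by $\theta^{\pm1}$ and a generating set $S_V$ of $V$. A path with endpoints in $V$ is a concatenation of edges labeled in $S_V$ and of subpaths, called \emph{excursions}, whose labels represent elements of the two associated subgroups.
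\end{lemma}
\begin{proof}
Cut the path at each vertex lying in $V$. A piece which is not an edge labeled in $S_V$ projects to a loop in the Bass--Serre tree that meets the vertex $V$ only at its ends. This loop leaves and returns by the same edge of the tree. The endpoints of the piece therefore lie in one left coset of one of the associated subgroups.
\end{proof}

\section{Quantitative stability}\label{sec:stability}

\subsection{Axioms}
As in \cite[Section~5.1]{AM}, we isolate the properties of the action which are used. Let $G$ act by isometries on a geodesic space $X$, let $H<G$, and suppose that $G$ and $H$ are finitely generated. Fix $x_0\in X$ and put $Y=Hx_0$. We assume the following.
\begin{enumerate}[label=(P\arabic*),ref=(P\arabic*)]
\item\label{P1} The map $h\mapsto hx_0$ is a quasi-isometric embedding of $H$.
\item\label{P2} There is $D>0$ with the following property. If $z,z'$ are points of $Y$ nearest to $x,x'\in X$ and $d_X(z,z')\ge D$, then every geodesic from $x$ to $x'$ passes within $D$ of $z$ and of $z'$.
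\item\label{P3} For each $\varepsilon\ge0$ there is $R$ so that, if $z,z'\in Y$ and $d_X(z,z')\ge R$, then only finitely many elements of $G$ move both $z$ and $z'$ by at most $\varepsilon$.
\end{enumerate}

An A/QI triple with $G$ finitely generated satisfies \ref{P1} and \ref{P3} by definition. Axiom \ref{P2} is a standard consequence of the quasi-convexity of $Y$ in the hyperbolic space $X$. Indeed, quasi-convexity bounds the Gromov products $(x\mid z')_z$ and $(x'\mid z)_{z'}$ uniformly. If $d_X(z,z')$ is large, then so is $(x'\mid z')_z=d_X(z,z')-(x'\mid z)_{z'}$, and hyperbolicity bounds $(x\mid x')_z$. The same applies at $z'$.

By \ref{P1}, nearest points of $Y$ exist. Choose a map $\rho\from G\to H$ so that $\rho(a)x_0$ is a point of $Y$ nearest to $ax_0$. Making the choice on coset representatives, we arrange that $\rho(1)=1$ and $\rho(ha)=h\rho(a)$ for all $h\in H$ and $a\in G$.

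\putinbox{For the rest of the section we fix the map $\rho$, a finite generating set $S$ of $G$, an integer $\kappa\ge\max_{s\in S}d_X(x_0,sx_0)$, and a constant $R\ge D$ for which \ref{P3} holds with $\varepsilon=2D+2$.}

Axiom \ref{P2} implies that, for all $a,b\in G$,
\begin{equation}\label{eq:lip}
d_X(\rho(a)x_0,\rho(b)x_0)\le\kappa\,d(a,b)+2D.
\end{equation}

\subsection{Counting exceptional depths}
Let $L\in\bN$. We say that $a\in G$ is \emph{$L$--exceptional} if there is $b\in G$ with
\[
d(a,b)\le L\qquad\text{and}\qquad d_X(\rho(a)x_0,\rho(b)x_0)\ge R.
\]
This property depends only on the coset $Ha$, as does the depth of $a$. We have no control over how deep an exceptional element may be, but we can count them.

\begin{lemma}\label{lem:count}
There is $C_0$ so that, for every $L\in\bN$, the $L$--exceptional elements lie in at most $e^{C_0L}$ cosets $Ha$.
\end{lemma}
\begin{proof}
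By \ref{P1}, the set
\[
\Phi=\{h\in H\mid R\le d_X(x_0,hx_0)\le R+\kappa+2D\}
\]
is finite. By \ref{P3} there is therefore a number $M$ so that, for each $h\in\Phi$, at most $M$ elements move both $x_0$ and $hx_0$ by at most $2D+2$. For each $w\in G$ fix a unit speed geodesic $\gamma_w$ from $x_0$ to $wx_0$.

Each coset contains exactly one element $a$ with $\rho(a)=1$. Suppose this $a$ is $L$--exceptional, with $b$ as in the definition. Let $aw$ be the first vertex on a geodesic from $a$ to $b$ for which $d_X(x_0,\rho(aw)x_0)\ge R$. Then $|w|\le L$, and $h=\rho(aw)$ belongs to $\Phi$ by \eqref{eq:lip}. Apply \ref{P2} to the geodesic $a\gamma_w$, whose length is at most $\kappa L$. We obtain integers $i,i'\in[0,\kappa L]$ with
\[
d_X(a\gamma_w(i),x_0)\le D+1\qquad\text{and}\qquad d_X(a\gamma_w(i'),hx_0)\le D+1.
\]

Suppose that $a$ and $a'$ give the same quadruple $(w,h,i,i')$, and let $g=a'a^{-1}$. Then
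\[
d_X(gx_0,x_0)\le d_X(gx_0,ga\gamma_w(i))+d_X(a'\gamma_w(i),x_0)\le2D+2.
\]
In the same way $g$ moves $hx_0$ by at most $2D+2$. So each quadruple arises from at most $M$ cosets. There are at most $(\#S+1)^L\cdot\#\Phi\cdot(\kappa L+1)^2$ quadruples, which proves the lemma.
\end{proof}

Let $E_L$ be the set of depths of $L$--exceptional elements, so that $\#E_L\le e^{C_0L}$. By \ref{P1} there is $K\ge1$ so that $d(h,h')\le K$ whenever $h,h'\in H$ satisfy $d_X(hx_0,h'x_0)\le\max\{R,\kappa+2D\}$. By \eqref{eq:lip}, the map $\rho$ is $K$--Lipschitz for the metric $d$.

\begin{proposition}\label{prop:projection}
If at most $N$ vertices of a path $q$ have depth in $E_L$, then
\[
d(\rho(q_-),\rho(q_+))\le K\left(\frac{\ell(q)}L+N+1\right).
\]
\end{proposition}
\begin{proof}
Traverse $q$ in a sequence of moves. From a vertex with depth in $E_L$, advance by one edge. From any other vertex, advance by $L$ edges, or to $q_+$ if fewer remain. There are at most $N$ moves of the first kind and at most $\ell(q)/L+1$ of the second. A move of the second kind starts at an element which is not $L$--exceptional. Hence every move changes the value of $\rho$ by at most $K$.
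\end{proof}

\begin{definition}
A number $r\in\bN$ is \emph{$L$--regular} if $r\ge L$ and $E_L\cap[r/L,Lr]=\emptyset$. Let $\mu(r)$ be the largest $L\in\bN$ for which $r$ is $L$--regular, and let $\mu(r)=1$ if there is none.
\end{definition}

\begin{lemma}\label{lem:mu}
The function $\mu$ is admissible.
\end{lemma}
\begin{proof}
Let $T\ge1$ and $L=\lfloor T\rfloor+1\le2T$. If $\mu(r)\le T$, then $r$ is not $L$--regular. So either $r<L$, or $r\in[n/L,nL]$ for some $n\in E_L$. Each of these ranges meets at most $2\log_2L+2$ dyadic intervals. The total is at most $(e^{C_0L}+1)(2\log_2L+2)$, which is bounded by $e^{CT}$ for a constant $C$ independent of $T$.
\end{proof}

\begin{lemma}\label{lem:closing}
Let $r$ be $L$--regular. Let $p$ be a path of depth at most $Lr$ which has at most $2r/L$ vertices of depth less than $r/L$, and suppose $\dep(p_-)+\dep(p_+)\le3r$. If $h_\pm$ are points of $H$ nearest to $p_\pm$, then
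\[
d(h_-,h_+)\le K\,\frac{\ell(p)+10r}{L}.
\]
\end{lemma}
\begin{proof}
Extend $p$ by geodesics to a path $q$ from $h_-$ to $h_+$. Then $\ell(q)\le\ell(p)+3r$, and $q$ has depth at most $Lr$. By regularity, a vertex of $q$ with depth in $E_L$ has depth less than $r/L$. Each added geodesic has at most one vertex of each depth, so it has at most $\lceil r/L\rceil\le2r/L$ such vertices. Apply Proposition~\ref{prop:projection} with $N\le6r/L$, and use $\rho(h_\pm)=h_\pm$ and $1\le r/L$.
\end{proof}

\subsection{Application to A/QI triples}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use only \ref{P1}--\ref{P3}. Set $F=\mu/(14K)$, which is admissible by Lemmas~\ref{lem:mu} and~\ref{lem:admissible}. Fix $r$ and let $L=\mu(r)$. If $L=1$, the three statements follow from the trivial bounds: $\tau\ge1$, an $r$--detour has length at least $3r$, and $d(h,h')\le4r$. So assume $L\ge2$. Then $r$ is $L$--regular.

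(1) Let $s=\lfloor r/L\rfloor$. Depth changes by at most one along an edge. The given quasi-geodesic therefore has a subpath $q$ of depth $r$ whose endpoints have depth $s$ and whose other vertices have depth greater than $s$. We have $\ell(q)\ge2(r-s)\ge r\ge L$. Only the two endpoints of $q$ can have depth less than $r/L$, so Lemma~\ref{lem:closing} gives
\[
d(q_-,q_+)\le2s+K\,\frac{\ell(q)+10r}L\le\frac{13K\ell(q)}L.
\]
It follows that $\ell(q)\le\tau\,d(q_-,q_+)+\tau\le14K\tau\ell(q)/L$. Hence $\tau\ge L/(14K)$.

(2) Let $p$ be an $r$--detour. If its depth exceeds $Lr$, then $\ell(p)\ge2(L-1)r\ge Lr$. Otherwise Lemma~\ref{lem:closing} applies. Since $\ell(p)\ge3r$, it gives
\[
r\le d(p_-,p_+)-2r\le d(h_-,h_+)\le\frac{5K\ell(p)}L.
\]
In both cases $\ell(p)\ge rF(r)$.

(3) Let $p$ be a geodesic from $a$ to $b$. It has length at most $r$ and depth at most $2r$. Its vertex at distance $i$ from $a$ has depth at least $r-i$, so at most $\lceil r/L\rceil\le2r/L$ of its vertices have depth less than $r/L$. Lemma~\ref{lem:closing} gives $d(h,h')\le11Kr/L\le r/F(r)$.
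\end{proof}

Since $F(r)\to\infty$, statement (1) shows that $H$ is strongly quasi-convex. In an A/QI triple $H$ is also hyperbolic, so we recover its stability.

\begin{remark}\label{rem:he}
Let $H$ be hyperbolically embedded in a finitely generated group $G$, and let $X$ be the Cayley graph used in \cite{Sisto16}, which is hyperbolic relative to the cosets of $H$. Axioms \ref{P1} and \ref{P3} hold (see \cite[Remark~5.4]{AM}), and so does \ref{P2} \cite[Lemma~1.15]{Sisto13}. The conclusion of Theorem~\ref{thm:main} therefore holds for $H$, whether or not $H$ is hyperbolic.
\end{remark}

\begin{remark}
Let $a$ have depth $r$, let $h\in H$ be nearest to $a$, and suppose $\mu(r)\ge2$. Proposition~\ref{prop:projection}, applied to a geodesic from $a$ to $h$, gives $d(\rho(a),h)\le4Kr/\mu(r)$. For actions on hyperbolic spaces this supplies a rate in the tracking theorem of Ding--Yang \cite{DY}.
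\end{remark}

\subsection{Divergence of the ambient group}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Let $g$ be loxodromic for an acylindrical action of $G$ on a hyperbolic space $X$, and let $H=\langle g\rangle$. Then $(G,X,H)$ is an A/QI triple, and we use the notation above. Choose $B\ge1$ with $|k|/B\le|g^k|\le B|k|$ for all $k\in\bZ$. Write $\rho(v)=g^{k(v)}$, so that $k(v)$ changes by at most $BK$ along an edge. Put
\[
\varepsilon=\frac1{7B^2},\qquad\eta=\frac\varepsilon{2B}.
\]
Throughout the proof $r$ is sufficiently large, in terms of these constants and $\mu$.

Let $n=\lfloor r/(2B)\rfloor$, so that $d(g^{-n},g^n)\le r$ and $n>\eta r$. Let $p$ be any of the paths in the definition of $\operatorname{div}(g^{-n},g^n,1)$. Each vertex $v$ of $p$ satisfies $|v|\ge n/(2B)-2\ge\varepsilon r$.

Let $q$ be the subpath which starts just after the last vertex with $k(v)<-\eta r$ and ends just before the next vertex with $k(v)>\eta r$. Then $|k(v)|\le\eta r$ along $q$, and
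\[
k(q_+)-k(q_-)\ge2\eta r-2BK\ge\eta r.
\]
Since $\rho$ is a $K$--Lipschitz retraction onto $H$, we have $d(v,\rho(v))\le(K+1)\dep(v)$. For $v$ on $q$ we also have $|\rho(v)|\le B\eta r=\varepsilon r/2$. Hence every vertex of $q$ has depth at least $\varepsilon r/(2K+2)$.

Let $L=\mu(r)$. As $\mu(r)\to\infty$, we may assume that $L\ge(2K+2)/\varepsilon$; in particular $r$ is $L$--regular. Suppose $\ell(p)\le Lr$. Then all vertices of $q$ have depth in $[r/L,Lr]$, and Proposition~\ref{prop:projection} with $N=0$ gives
\[
\frac{\eta r}B\le d(\rho(q_-),\rho(q_+))\le K\left(\frac{\ell(p)}L+1\right).
\]
For large $r$ this forces $\ell(p)\ge\eta Lr/(2BK)$. The same bound is trivial if $\ell(p)>Lr$. So $\Div_G(r)/r\ge\eta\,\mu(r)/(2BK)$ for all large $r$, and Lemmas~\ref{lem:mu} and~\ref{lem:admissible} finish the proof.
\end{proof}

\section{A family of HNN extensions}\label{sec:hnn}

Let $A$ be a group with a finite generating set $S_A$, and let $y\in S_A$ have infinite order. Put $V=A\times\langle t\rangle$, where $\langle t\rangle\cong\bZ$, and define
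\[
G(A,y)=\langle V,\theta\mid\theta t\theta^{-1}=ty\rangle.
\]
This group is finitely presented if $A$ is.

\putinbox{In this section $G=G(A,y)$, with generating set $S_A\cup\{t^{\pm1},\theta^{\pm1}\}$. We put $H=\langle\theta\rangle$ and let $T$ be the Bass--Serre tree. For $m\in\bZ$ we write $\|m\|$ for the length of $y^m$ in the word metric of $(A,S_A)$.}

The function $\|\cdot\|$ is symmetric and subadditive, and $\|m\|\le|m|$. Let $\chi,\phi\from G\to\bZ$ be the homomorphisms which vanish on $A$ and record the exponent sums of $\theta$ and of $t$, respectively. Then
\begin{equation}\label{eq:abel}
|g|\ge|\chi(g)|+|\phi(g)|\qquad\text{and}\qquad\dep(g)\ge|\phi(g)|.
\end{equation}
It follows that $\theta^it^m$ has depth $|m|$, and that $\theta^i$ is its unique nearest point in $H$.

\begin{lemma}\label{lem:aqi}
The triple $(G,T,H)$ is an A/QI triple, and $G$ is acylindrically hyperbolic.
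\end{lemma}
\begin{proof}
The vertices $\theta^iV$ span a line in $T$ along which $\theta$ translates, so $H$ is quasi-isometrically embedded. The edges $[\theta^{-1}V,V]$ and $[V,\theta V]$ have stabilizers $\langle t\rangle$ and $\langle ty\rangle$. These intersect trivially because $y$ has infinite order. Hence any two consecutive edges of the line have trivial pointwise stabilizer.

Let $\varepsilon\ge0$ be an integer, and let $z,z'$ be vertices of the line with $d_T(z,z')\ge2\varepsilon+2$. Let $\beta\subset[z,z']$ be the segment of length two starting at distance $\varepsilon$ from $z$. If $g$ moves $z$ and $z'$ by at most $\varepsilon$, then $\beta\subset g[z,z']$. So $g^{-1}\beta$ is a subsegment of $[z,z']$ whose midpoint is at distance between $1$ and $2\varepsilon+1$ from $z$. The restriction of $g^{-1}$ to $\beta$ determines $g$, so there are at most $4\varepsilon+2$ such elements.

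Thus the action is acylindrical along $H$, and $\theta$ is WPD. Finally, $G$ contains $\langle t,y\rangle\cong\bZ^2$, so it is not virtually cyclic.
\end{proof}

\subsection{Upper bounds}
The element $t^m$ commutes with all the generators except $\theta^{\pm1}$, and
\begin{equation}\label{eq:conj}
t^{-m}\theta t^m=y^m\theta.
\end{equation}
Fix a shortest word $w_m$ over $S_A$ representing $y^m$. Given a path $p$, replace each letter $\theta^{\pm1}$ of its label by $(w_m\theta)^{\pm1}$, and read the resulting word starting from $p_-t^m$. By \eqref{eq:conj} this gives a path $p^{(m)}$ from $p_-t^m$ to $p_+t^m$, with
\[
\ell(p^{(m)})\le(\|m\|+1)\,\ell(p).
\]
The values of $\phi$ on $p^{(m)}$ are those on $p$, increased by $m$.

\begin{proposition}\label{prop:upper}
Let $m,r\in\bN$.
\begin{enumerate}
\item Some $3(\|m\|+1)$--quasi-geodesic with endpoints in $H$ has depth in $[m,2m]$.
\item If $r\le m$, then some $r$--detour has length at most $2m+3r(\|m\|+1)$.
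\item There are $a,b$ with $d(a,b)\le\dep(a)=m$ whose nearest points in $H$ are at distance $\lfloor m/(\|m\|+1)\rfloor$.
\item If $4r\le m$, then $\Div_G(r)\le4m+8r(\|m\|+1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Take the path from $1$ to $\theta^m$ labeled $t^m(w_m\theta)^mt^{-m}$. Its depth lies between $m$ and $m+\|m\|\le2m$. Its image under $(\chi,\phi)$ runs along three sides of a square in $\bZ^2$ without backtracking. If the label of a subpath $q$ contains $k$ letters from $\{t^{\pm1},\theta\}$, then $d(q_-,q_+)\ge k/3$ by \eqref{eq:abel}. On the other hand $\ell(q)\le(k+1)(\|m\|+1)$, and the claim follows.

(2) Take the path from $t^r$ to $\theta^{3r}t^r$ labeled $t^{m-r}(w_m\theta)^{3r}t^{r-m}$. We have $\phi\ge r$ along it, and $\chi$ differs by $3r$ at its ends. By \eqref{eq:abel} it is an $r$--detour.

(3) Take $a=t^m$ and $b=\theta^it^m$, where $i=\lfloor m/(\|m\|+1)\rfloor$. By \eqref{eq:conj}, $d(a,b)\le i(\|m\|+1)\le m$.

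(4) We bound $\operatorname{div}(a,b,c)$ when $d(a,b)\le r$. We may assume $c=1$. Let $r_0=\min\{|a|,|b|\}$. If $r_0\ge2r$, then a geodesic from $a$ to $b$ stays at distance at least $r_0/2$ from $1$. So assume $r_0<2r$, which gives $|a|,|b|\le3r$. By symmetry it suffices to join $a$ to $\theta^r$ by a path of length at most $2m+4r(\|m\|+1)$ which stays at distance at least $r_0/2$ from $1$.

Choose $e\in\{\pm1\}$ with $e\phi(a)\ge0$. The path has three parts. The first runs through the vertices $at^{ek}$, $0\le k\le m$, and these satisfy
\[
|at^{ek}|\ge\max\{|a|-k,\,k\}\ge|a|/2.
\]
For the second, let $p$ be a geodesic from $a$ to $1$ followed by the path labeled $\theta^r$. Then $\ell(p)\le4r$, and $|\phi|\le3r$ along $p$. The path $p^{(em)}$ joins $at^{em}$ to $\theta^rt^{em}$, and along it $|\phi|\ge m-3r\ge r>r_0/2$. The third part runs from $\theta^rt^{em}$ to $\theta^r$ through the vertices $\theta^rt^{ek}$, on which $\chi=r>r_0/2$.
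\end{proof}

\subsection{A lower bound}

\begin{lemma}\label{lem:undistorted}
For all $k,m\in\bZ$ we have $|t^ky^m|\ge\frac12\|m\|$.
\end{lemma}
\begin{proof}
Decompose a geodesic from $1$ to $t^ky^m$ as in Lemma~\ref{lem:excursion}. The label of an excursion represents $t^i$ or $(ty)^i$ for some $i$. Applying $\phi$ shows that the excursion has length at least $|i|$. Replacing each excursion by the word $t^i$ or $(ty)^i$ at most doubles the length, and gives a word in the generators of $V$. Now project $V$ onto $A$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $r\ge32$, then $\Div_G(r)\ge\frac r{24}\min\{\|m\|:|m|\ge r/24\}$.
\end{proposition}
\begin{proof}
Let $n=\lfloor r/2\rfloor$, so that $n\ge16$ and $n\ge r/3$. Let $p$ be a path from $\theta^{-n}$ to $\theta^n$ whose vertices are at distance at least $n/2-2$ from $1$. For $-n<i\le n$, let $e_i$ be the first edge of $p$ lying over the edge $[\theta^{i-1}V,\theta^iV]$ of $T$. These edges occur in order along $p$. For some $k_i\in\bZ$, the edge $e_i$ runs from $\theta^{i-1}(ty)^{k_i}$ to $\theta^it^{k_i}$.

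Suppose $|i|\le n/4$. Since $\theta^it^{k_i}$ is a vertex of $p$, we have $|i|+|k_i|\ge n/2-2$, and so $|k_i|\ge n/8\ge r/24$. The subpath between $e_{i-1}$ and $e_i$ joins $\theta^{i-1}t^{k_{i-1}}$ to $\theta^{i-1}t^{k_i}y^{k_i}$. By Lemma~\ref{lem:undistorted} its length is at least $\frac12\|k_i\|$. These subpaths occupy disjoint portions of $p$, and there are at least $n/4\ge r/12$ of them.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The critical rate}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
We have $G_0=G(A,y)$, where
\[
A=\langle y,u,v\mid uyu^{-1}=y^2,\ vuv^{-1}=u^2\rangle.
\]
This is an HNN extension, with stable letter $v$, of the Baumslag--Solitar group $B=\langle y,u\mid uyu^{-1}=y^2\rangle$. In particular $y$ has infinite order, and $G_0$ is acylindrically hyperbolic by Lemma~\ref{lem:aqi}. It is well known that $\langle y\rangle$ is doubly exponentially distorted in $A$. We verify the two estimates that we need.

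The identities $u^{2j}=vu^jv^{-1}$ and $u^{2j+1}=vu^jv^{-1}u$ show that $u^j$ has length at most $1+3\log_2j$ for $j\ge1$. Since $y^{2^j}=u^jyu^{-j}$, we get $\|2^j\|\le3+6\log_2j$. For $r\in I_j$, Proposition~\ref{prop:upper}(4) with $m=2^{j+3}$ now gives $\Div_{G_0}(r)=O(r\log\log r)$.

For the other estimate, let $B$ act on $\bR$ by $y(x)=x+1$ and $u(x)=2x$. Each generator at most doubles $|x|+1$. So if $y^m$ has length $k$ in $B$, then $|m|\le2^k$.

Now suppose $\|m\|=k$, and apply Lemma~\ref{lem:excursion} to a geodesic from $1$ to $y^m$ in $A$. An excursion of length $k'$ represents some $u^i$. Killing $y$ maps $A$ onto $\langle u,v\mid vuv^{-1}=u^2\rangle\cong B$, so $|i|\le2^{k'}$ by the previous paragraph. Replacing each excursion by $u^i$ shows that $y^m$ has length at most $2^k$ in $B$. Hence $|m|\le2^{2^k}$. Thus $\|m\|\ge\log_2\log_2|m|$ for $|m|\ge2$, and Proposition~\ref{prop:lower} gives the matching lower bound.
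\end{proof}

\begin{remark}
An element whose axis is contracting, even in the weak sense used in \cite{BT}, forces the divergence to be at least quadratic; see the proof of \cite[Corollary~2.13]{BT}. So $G_0$ is a finitely presented acylindrically hyperbolic group with no contracting element in any Cayley graph for a finite generating set.
\end{remark}

\subsection{Prescribed rates}
We use Ol'shanskii's description of the length functions of subgroups, in the cyclic case. The first assertion is from \cite{Ols99} and the second from \cite{Ols97}.

\begin{theorem}[Ol'shanskii]\label{thm:ols}
Let $\nu\from\bZ\to\bZ_{\ge0}$ be symmetric and subadditive, and vanish exactly at $0$. Suppose there is $c$ with $\#\{m\mid\nu(m)\le r\}\le c^r$ for all $r\in\bN$. Then there are a finitely generated group $A$, an element $y\in A$ and a constant $C$ so that
\[
\nu(m)/C\le|y^m|_A\le C\nu(m)\qquad\text{for all }m\in\bZ.
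\]
If $\nu$ is computable, then $A$ can be taken to be finitely presented.
\end{theorem}

The element $y$ has infinite order, and adding $y^{\pm1}$ to the generating set only changes $C$.

\begin{lemma}\label{lem:weights}
Let $(m_j)_{j\ge0}$ and $(\lambda_j)_{j\ge0}$ be sequences in $\bN$ with $m_0=1$. Suppose there is $C$ with $\#\{j\mid\lambda_j\le L\}\le e^{CL}$ for all $L\ge1$. Then
\[
\nu(m)=\min\{\lambda_{j_1}+\dots+\lambda_{j_k}\mid k\ge0,\ m=\pm m_{j_1}\pm\dots\pm m_{j_k}\}
\]
satisfies the hypotheses of Theorem~\ref{thm:ols}. If $m_j=2^j$ and $(\lambda_j)$ is computable, then $\nu$ is computable.
\end{lemma}
\begin{proof}
Only the growth condition and the last sentence need proof. We have $\sum_je^{-C'\lambda_j}\le\sum_{L\in\bN}e^{(C-C')L}$, so we can choose $C'$ with $2\sum_je^{-C'\lambda_j}\le\frac12$. The number of signed expressions of total weight at most $r$ is then at most
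\[
e^{C'r}\sum_{k\ge0}\Bigl(2\sum_je^{-C'\lambda_j}\Bigr)^k\le2e^{C'r}.
\]

Now let $m_j=2^j$ and $m\ne0$. An expression for $m$ of least weight has $k\le\lambda_0|m|$ terms, and no non-empty subsum of it vanishes. Order the terms so that $j_1\le\dots\le j_k$. The sum of the terms from the $s$th onward is a non-zero multiple of $2^{j_s}$, so $2^{j_s}\le|m|+\sum_{i<s}2^{j_i}$. By induction, $2^{j_s}\le2^{s-1}|m|$. So $\nu(m)$ can be found by a finite search.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $m_j=2^j$ and $\lambda_j=\min_{I_j}F$. Admissibility of $F$ is precisely the hypothesis of Lemma~\ref{lem:weights}. Let $(A,y)$ be given by Theorem~\ref{thm:ols} for the resulting $\nu$, taking $A$ finitely presented if $F$ is computable. Let $G=G(A,y)$. By Lemma~\ref{lem:aqi}, $(G,T,\langle\theta\rangle)$ is an A/QI triple and $G$ is acylindrically hyperbolic.

If $r\in I_j$, then $\nu(2^j)\le\lambda_j\le F(r)$. By subadditivity there is $C_1$, independent of $r$, with
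\[
\|2^{j+i}\|+1\le C_1F(r)\qquad\text{for }0\le i\le3.
\]
The four statements now follow from the corresponding parts of Proposition~\ref{prop:upper}. Take $m=2^{j+1}$ in (1) and (2), $m=2^j$ in (3), and $m=2^{j+3}$ in (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
If $G$ exists, then $f|_{\bN}$ is admissible by Theorem~\ref{thm:div}, and Lemma~\ref{lem:admissible}(3) gives the stated condition.

Conversely, suppose the condition holds. Then $F=\lceil f\rceil$ is admissible. The group constructed from $F$ in the previous proof has $\Div_G(r)=O(rf(r))$, and it is finitely presented if $F$ is computable. Since $f(r)/r$ is non-increasing, $f$ is subadditive. So if $0\ne m=\pm2^{j_1}\pm\dots\pm2^{j_k}$, then
\[
f(|m|)\le f(2^{j_1})+\dots+f(2^{j_k})\le\lambda_{j_1}+\dots+\lambda_{j_k}.
\]
Hence $\nu(m)\ge f(|m|)$. As $f(r/24)\ge f(r)/24$, Proposition~\ref{prop:lower} shows that $\Div_G(r)$ is at least a positive multiple of $rf(r)$ for $r\ge32$.
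\end{proof}

If $H$ is \emph{$\sigma$--contracting} in the sense of \cite{AH}, then $d(h,h')\le\sigma(d(a,H))$ whenever $d(a,b)\le d(a,H)$ and $h,h'\in H$ are nearest to $a,b$. The next statement answers question (3) of \cite[Section~1.4]{AH} affirmatively.

\begin{corollary}\label{cor:AH}
Let $\sigma\from\bN\to[0,\infty)$ satisfy $\liminf_{r\to\infty}\sigma(r)/r=0$. There are a group $G$, a finite generating set $S$ and a generalized loxodromic element $\theta\in S$ so that $n\mapsto\theta^n$ is an isometric embedding and $\langle\theta\rangle$ is not $\sigma$--contracting.
\end{corollary}
\begin{proof}
Let $m_0=1$, and for $j\ge1$ choose $m_j\ge j^2$ with $\sigma(m_j)\le m_j/j^2$. Apply Lemma~\ref{lem:weights} and Theorem~\ref{thm:ols} with $\lambda_j=j+1$, and let $G=G(A,y)$. The element $\theta$ is WPD by Lemma~\ref{lem:aqi}, and $|\theta^n|=|n|$ by \eqref{eq:abel}. Since $\|m_j\|=O(j)$, for large $j$ we have
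\[
\left\lfloor\frac{m_j}{\|m_j\|+1}\right\rfloor>\frac{m_j}{j^2}\ge\sigma(m_j).
\]
Now use Proposition~\ref{prop:upper}(3).
\end{proof}

\subsection{Comparison with stability}
We finish by checking that the conclusion of Theorem~\ref{thm:main} can fail for a stable subgroup. The example is in the style of the small cancellation groups of \cite{AH,ACGH19}.

\begin{example}\label{ex:stable}
Choose integers $\lambda_j$, for $j\ge6$, with $50\le\lambda_j<2^j$, $\lambda_j\to\infty$ and $\lambda_j=o(\log j)$. Writing $m=2^j$, put
\[
W_j=a^m\prod_{k=1}^{\lambda_j}b^kc^{m-k},\qquad R_j=a^{-m}t^mW_jt^{-m}.
\]
Let $G=\langle a,b,c,t\mid R_j,\ j\ge6\rangle$ and $H=\langle a\rangle$.

The cyclic word $R_j$ consists of $\lambda_j+4$ blocks of length $m$. For $1<k<\lambda_j$, the word $cb^kc^{m-k}b$ occurs only once among all the cyclic relators and their inverses. A piece of $R_j$ therefore meets at most eight blocks, and the presentation is $C'(1/6)$.

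The exponent sums of $a$ and of $t$ define homomorphisms $G\to\bZ$. In particular the powers of $a$ span a geodesic. A geodesic in a $C'(1/6)$ group is Morse if its longest common subword with a relator of length at most $n$ has length $o(n)$ \cite[Corollary~4.14]{ACGH19}. The longest power of $a$ in $R_j$ has length $|R_j|/(\lambda_j+4)$, so $H$ is stable.

Let $r=m/4$. The path from $t^r$ to $a^mt^r$ labeled $t^{m-r}W_jt^{r-m}$ is an $r$--detour, as the two exponent sums show. Its length is at most $4(\lambda_j+3)r$. Any function $F$ satisfying Theorem~\ref{thm:main}(2) thus has $F(2^{j-2})=o(\log j)$, and so is not admissible by Lemma~\ref{lem:admissible}(2). In particular $H$ belongs to no A/QI triple $(G,X,H)$.
\end{example}

\section{Questions}\label{sec:questions}

Theorem~\ref{thm:sharp} realizes every admissible function as an upper bound. Our two-sided estimates need the regularity assumed in Theorem~\ref{thm:spectrum}.

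\begin{question}
Which irregular subquadratic functions are equivalent to the divergence of a finitely generated acylindrically hyperbolic group?
\end{question}

Our examples with divergence $o(r\log r)$ contain cyclic subgroups which are more than exponentially distorted. It is natural to ask whether the critical rate changes in classes of groups where this cannot happen.

\begin{question}
Can a finitely generated acylindrically hyperbolic linear group have divergence $o(r\log r)$?
\end{question}

\end{document}
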